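\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\C{\mathbb{C}}
\newcommand{\fe}{\mathrm{e}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Polynomial stability for the NLS equation]{Stability of the cubic Schr\"odinger flow on $\T$ and convergence of Fourier integrators without exponential loss}
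\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We prove that the flow of the defocusing cubic nonlinear Schr\"odinger equation on the circle is polynomially stable. That is, for any $s\ge0$ and $R,T\ge1$, two solutions whose initial data have $H^s$ norm at most $R$ satisfy
$$
\|u(t)-v(t)\|_{H^s(\T)}\le C(RT)^\kappa\|u(0)-v(0)\|_{H^s(\T)},\qquad |t|\le T,
$$
where $C$ and $\kappa$ depend only on $s$. The standard bound is exponential in $R$ and $T$, and for the focusing equation this cannot be avoided. As a consequence, the Fourier integrator of Wu and Yao satisfies
$$
\|u(t_n)-u^n\|_{H^\gamma(\T)}\le C(RT)^\kappa\tau
$$
for large data in $H^\gamma$, $\gamma>\frac32$, up to times that are a power of $1/\tau$. Moreover, the split-step Fourier method solves the semiclassical equation at a cost polynomial in $1/\hbar$, the final time and the inverse tolerance, also after wave breaking. After a renormalization of the phase, it converges at an algebraic rate for data in Sobolev spaces slightly below $L^2$.
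\end{abstract}

\maketitle

\section{Introduction}

This paper is about the propagation of errors in the defocusing cubic nonlinear Schr\"odinger equation (NLS) on a torus:
\begin{equation}\label{model}
\left\{\begin{aligned}
&i\partial_tu+\partial_{xx}u=|u|^2u,\quad t\in\R,\ x\in\T=\R/2\pi\Z,\\
&u(0,x)=u_0(x).
\end{aligned}\right.
\end{equation}
By Bourgain's theorem \cite{Bo}, \eqref{model} is globally well-posed in $H^s(\T)$ for $s\ge0$. We write $u(t)=\Phi_tu_0$. The flow conserves the mass and, for $s\ge\frac12$, the momentum,
$$
M(u)=\frac1{2\pi}\int_\T|u|^2\,dx,\qquad P(u)=\frac1{2\pi}\int_\T u\,\partial_x\bar u\,dx .
$$
We also use the renormalized, or Wick ordered, flow $\widetilde\Phi_tu_0=\fe^{2itM(u_0)}\Phi_tu_0$.

Much work on the numerical solution of \eqref{model} has aimed at reducing the regularity needed for a given order. For splitting methods, each order costs two derivatives \cite{Lubich}. For low-regularity integrators, Ostermann and Schratz \cite{OS} obtained first order at the cost of one derivative, and Bruned and Schratz \cite{BS} gave a framework for higher orders. Wu and Yao \cite{WY} then reached first order in $H^\gamma$, $\gamma>\frac32$, at no cost. Rates in $L^2$ for data in $H^s$, $0<s\le1$, were proved in \cite{LW,ORS} and recently improved by Cao, Li, Wu and Yao \cite{CLWY}. Luo, Wang and Wang \cite{LWW} obtained third order in $L^2$ for $H^2$ data.

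In these works the local errors are summed by Gronwall's inequality, or by iterating a local estimate. The resulting bound has the form
\begin{equation}\label{gronwall}
\exp(CTR^a)\,\tau^\nu,\qquad a,\nu>0,
\end{equation}
where $\tau$ is the step size, $T$ the final time and $R$ the size of the solution. It gives no information once $TR^a$ is much larger than $\log(1/\tau)$, whatever the quality of the scheme. This excludes three regimes of interest: long times, the semiclassical limit, and data rougher than $L^2$, whose truncations have large norm.

For long times, better results are known when the nonlinearity is weak \cite{BCF,FMS,GL}, or on $\R^d$ when the solution scatters \cite{CS}. For the Benjamin--Ono and Calogero--Sutherland equations, Alama Bronsard, Chen and Dolbeault \cite{ACD} derived schemes with linear error growth from explicit solution formulas. They point out that the Hardy space structure behind these formulas is absent for NLS. For \eqref{model} itself, the Birkhoff coordinates of Gr\'ebert and Kappeler \cite{GK} show that the linearization about one fixed smooth solution grows at most linearly in time, as for integrable ordinary differential equations \cite{HLW}. The constant there comes from a compactness argument, which does not control its dependence on the size of the data.

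For the semiclassical equation
\begin{equation}\label{semi}
i\hbar\,\partial_tv+\tfrac{\hbar^2}2\partial_{xx}v=|v|^2v,\qquad 0<\hbar\le1,
\end{equation}
splitting methods are widely used \cite{BJM}. Carles \cite{Carles} proved error estimates for them as long as the limiting Euler system has a smooth solution. After that time the solution develops rapid oscillations \cite{JLM}. To our knowledge, the error bounds available there are exponential in $1/\hbar$.

In this paper we show that the exponential in \eqref{gronwall} is not needed. The Lipschitz constant of the flow is bounded by a polynomial in the time and in the norm of the data.

We first outline the argument. Equation \eqref{model} is the compatibility condition of a linear $2\times2$ system with a spectral parameter $\lambda$ \cite{ZS}. For $\im\lambda\ne0$, let $F(t,x;\lambda)$ be the matrix of its two Floquet solutions, and let a dot denote the derivative along a family of solutions. The matrix $\Lambda=\dot FF^{-1}$ encodes the solution of the linearized equation. It is determined by its singularity on the real axis and its behaviour at infinity. If $\cT$ is the transfer matrix from a point $(0,y)$ to $(t,x)$, then
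\begin{equation}\label{main-id}
\Lambda(t,x)=\dot\cT\cT^{-1}+\cT\,\Lambda(0,y)\,\cT^{-1}.
\end{equation}
The first term is entire in $\lambda$, so only the second contributes to the singularity. In general $\cT$ is exponentially large. However, the point $y$ is at our disposal, and it may depend on $\lambda$. The main step is to show that near each real $\lambda_0$ there is a choice of $y$ for which $\cT$ is only polynomially large. For $u=0$ one takes the foot $y=x+4\lambda_0t$ of the linear ray. For a large solution we have no formula for $y$, and we find it by combining a continuity argument with the maximum principle.

Now we state the main theorem.

\begin{theorem}\label{thm:main}
For every $s\ge0$ there exist $C,\kappa>0$, depending only on $s$, with the following property. If $R,T\ge1$ and $\|u_0\|_{H^s},\|v_0\|_{H^s}\le R$, then
\begin{equation}\label{lip}
\|\Phi_tu_0-\Phi_tv_0\|_{H^s}\le C(RT)^\kappa\|u_0-v_0\|_{H^s},\qquad |t|\le T.
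\end{equation}
Moreover, there exist absolute constants $C,\kappa$ such that, if $\|u_0\|_{L^2},\|v_0\|_{L^2}\le R$, then
\begin{equation}\label{lip-neg}
\|\widetilde\Phi_tu_0-\widetilde\Phi_tv_0\|_{H^{-1/16}}\le C(RT)^\kappa\|u_0-v_0\|_{H^{-1/16}},\qquad |t|\le T.
\end{equation}
\end{theorem}

It follows that, for any one-step method, the global error is at most a polynomial times the sum of the local errors (Lemma \ref{lem:fan}). No stability property of the method is needed. We apply this first to the integrator of \cite{WY}, which is $u^0=u_0$, $u^{n+1}=\Psi(u^n)$, where, with $M_0=M(u_0)$ and $P_0=P(u_0)$,
\begin{equation}\label{WY}
\begin{aligned}
\Psi(f)={}&\fe^{i\tau(\partial_x^2-2M_0-2P_0\partial_x^{-1})}f+2i\tau M_0\Pi_0f-i\tau\Pi_0(|f|^2f)\\
&-\tfrac12\partial_x^{-2}\big[(\fe^{-i\tau\partial_x^2}\bar f)\,\fe^{i\tau\partial_x^2}(f^2)\big]+\tfrac12\fe^{i\tau\partial_x^2}\partial_x^{-2}\big[|f|^2f\big]\\
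&+\partial_x^{-1}\big[(\fe^{i\tau\partial_x^2}f)\,\partial_x^{-1}|\fe^{i\tau\partial_x^2}f|^2\big]-\fe^{i\tau\partial_x^2}\partial_x^{-1}\big[f\,\partial_x^{-1}|f|^2\big].
\end{aligned}
\end{equation}
Here $\Pi_N$ is the projection onto the frequencies $|k|\le N$, so $\Pi_0$ is the mean. We write $t_n=n\tau$.

\begin{theorem}\label{thm:WY}
For every $\gamma>\frac32$ there exist $C,\kappa>0$, depending only on $\gamma$, such that the following holds. If $R,T\ge1$, $\|u_0\|_{H^\gamma}\le R$ and $C(RT)^\kappa\tau\le1$, then the numerical solution given by \eqref{WY} satisfies
$$
\|u(t_n)-u^n\|_{H^\gamma}\le C(RT)^\kappa\tau,\qquad 0\le t_n\le T.
$$
\end{theorem}

Thus the scheme remains accurate, for large data and without loss of regularity, over times that are a power of $1/\tau$ rather than a logarithm.

Next we consider the fully discrete split-step Fourier method,
\begin{equation}\label{split}
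u^0=\Pi_Nu_0,\qquad u^{n+1}=\fe^{i\tau\partial_x^2}I_N\big(\fe^{-i\tau|u^n|^2}u^n\big),
\end{equation}
where $I_N$ is trigonometric interpolation at $2N+1$ equidistant points.

\begin{theorem}\label{thm:split}
There exist absolute constants $C,\kappa$ such that, if $R,T\ge1$, $\|u_0\|_{H^1}\le R$, $N\ge R^2$ and $\tau\le T^{-1}N^{-7}$, then the numerical solution given by \eqref{split} satisfies
$$
\|u(t_n)-u^n\|_{L^2}\le C(RT)^\kappa N^{-1},\qquad 0\le t_n\le T.
$$
\end{theorem}

Because the dependence on $R$ is polynomial, these results reach the other two regimes mentioned above.

\begin{corollary}\label{cor:semi}
Let $A,T\ge1$ and $0<\hbar,\varepsilon\le1$. Two solutions of \eqref{semi} with $L^2$ norm at most $A$ satisfy
$$
\|v(t)-\tilde v(t)\|_{L^2}\le C(AT/\hbar)^\kappa\|v(0)-\tilde v(0)\|_{L^2},\qquad |t|\le T.
$$
If $\|v(0)\|_{H^1}\le A/\hbar$, the split-step Fourier method computes $v(T)$ with $L^2$ error at most $\varepsilon$ in at most $C\big(AT/(\hbar\varepsilon)\big)^\kappa$ arithmetic operations. The constants $C,\kappa$ are absolute.
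\end{corollary}

Below $L^2$ the phase has to be renormalized. Guo and Oh \cite{GO} showed this for $-\frac18<s<0$, and constructed solutions of the renormalized equation by compactness. We obtain a rate of convergence for a numerical method.

\begin{corollary}\label{cor:neg}
There exist $\alpha_0>0$ and $m\in\mathbb N$ such that the following holds for $0<\alpha\le\alpha_0$, $u_0\in H^{-\alpha}$ and $T\ge1$. As $L\to\infty$, $\widetilde\Phi_t\Pi_Lu_0$ converges in $C([0,T];H^{-1/16})$ to a limit $u$. If $u^n$ is computed by \eqref{split} from the datum $\Pi_Lu_0$, with $N=L^m$ and $\tau=T^{-1}N^{-7}$, then for all large integers $L$,
$$
\big\|u(t_n)-\fe^{2it_nM(\Pi_Lu_0)}u^n\big\|_{H^{-1/16}}\le CL^{-1/32},\qquad 0\le t_n\le T,
$$
where $C$ depends only on $T$ and $\|u_0\|_{H^{-\alpha}}$.
\end{corollary}

\begin{remark}\label{rem:sharp}
The solutions $A\fe^{-iA^2t}$ show that the Lipschitz constant in \eqref{lip} is at least $cR^2T$. For the focusing equation Theorem \ref{thm:main} is false: if $A\in\mathbb N$, the linearization about $A\fe^{iA^2t}$ has the solution $(1+i)\fe^{iA^2t}\fe^{A^2t}\cos Ax$. The exponents $\kappa$ given by our proof can be computed but are very large, and $\alpha_0$ is correspondingly small. We have not tried to optimize them.
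\end{remark}

Several tools come from elsewhere. The Riccati variable is classical, and its use for rough solutions is related to the work of Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV}. The choice of $y$ plays the role of the stationary point in the method of Deift and Zhou \cite{DZ}. Lemma \ref{lem:complex}(ii) is an elementary relative of the Denjoy--Carleman--Ahlfors theorem and of the monotonicity formula in \cite{ACF}. We use almost analytic cutoffs as in \cite{HS}, and slowly varying Fourier weights in the spirit of the $I$-method \cite{CKSTT}.

The rest of the paper has five parts. Section \ref{sec:pre} fixes the notation and collects some lemmas. In Section \ref{sec:lin} we bound the Fourier coefficients of the linearized flow. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the results on numerical schemes in Section \ref{sec:num}. Section \ref{sec:con} contains concluding remarks.

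\section{Preliminary}\label{sec:pre}

\subsection{Some notations}
The constants $C,\kappa$, and those implicit in $\lesssim$ and $O(\cdot)$, may change from line to line. They depend at most on the Sobolev index under discussion. We write $\|f\|=\|f\|_{L^2(\T)}$, $\langle k\rangle=(1+k^2)^{1/2}$ and $\hat f_k=\Pi_0(\fe^{-ikx}f)$. The operator $\partial_x^{-1}$ has symbol $(ik)^{-1}$ for $k\ne0$ and $0$ for $k=0$.

For vectors and matrices, $|\cdot|$ is the Euclidean norm or the operator norm, and $\sigma_3=\operatorname{diag}(1,-1)$. A complex number is written $\lambda=\xi+i\eta$, and $D(\lambda_0,r)$ is the open disc with centre $\lambda_0$ and radius $r$.

The Bourgain norm is
$$
\|f\|_{X^{s,b}}^2=\sum_{k\in\Z}\int_\R\langle k\rangle^{2s}\langle\sigma+k^2\rangle^{2b}|\mathcal F_{t,x}f(\sigma,k)|^2\,d\sigma,
$$
and $X^{s,b}(I)$ is the space of restrictions to a time interval $I$. From now on $b=\frac{17}{32}$. For a symbol $\mu(k_1,k_2,k_3)$ we define $\cN_\mu(f,g,h)$ by its Fourier coefficients,
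$$
\sum_{k=k_1-k_2+k_3}\mu\,\hat f_{k_1}\overline{\hat g_{k_2}}\,\hat h_{k_3}.
$$
In such sums the phase function is
$$
\Omega=k^2-k_1^2+k_2^2-k_3^2=2(k-k_1)(k-k_3).
$$

\subsection{Some preliminary estimates}

\begin{lemma}\label{lem:X}
Let $I=[t_0,t_1]$ with $|I|\le1$.
\begin{itemize}
\item[(i)] If $f$ is smooth and $i\partial_tf+\partial_{xx}f=G$ on $I$, then
$$
\sup_{t\in I}\|f(t)\|_{H^s}\lesssim\|f\|_{X^{s,b}(I)}\lesssim\|f(t_0)\|_{H^s}+|I|^{\frac1{32}}\|G\|_{X^{s,-7/16}(I)}.
$$
Moreover, $\|1_If\|_{X^{0,7/16}}\lesssim\|f\|_{X^{0,b}(I)}$.
\item[(ii)] If $|\mu|\le\langle\Omega\rangle^{1/16}$, then
$$
\|\cN_\mu(f,g,h)\|_{X^{0,-7/16}}\lesssim\|f\|_{X^{0,7/16}}\|g\|_{X^{0,7/16}}\|h\|_{X^{0,7/16}}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is standard; see \cite[Lemma 2.1]{GTV} and \cite[Section 2.6]{Tao}. For (ii), pair with a fourth function. Up to signs, $\Omega$ is the sum of the four modulations $\sigma_j+k_j^2$, so $\langle\Omega\rangle\lesssim\prod_j\langle\sigma_j+k_j^2\rangle$. Replace the space-time Fourier transforms by their moduli. Then apply H\"older's inequality and Bourgain's estimate $\|f\|_{L^4(\R\times\T)}\lesssim\|f\|_{X^{0,3/8}}$ \cite{Bo}, noting that $\frac38+\frac1{16}=\frac7{16}$.
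\end{proof}

The next lemma concerns matrix-valued holomorphic functions $A$. Recall that $\log|A|$ is subharmonic.

\begin{lemma}\label{lem:complex}
Let $\lambda_0\in\R$.
\begin{itemize}
\item[(i)] If $A$ is holomorphic in $D(\lambda_0,r)$ and $|A|\le B/|\eta|$ there, then $|A|\le3B/r$ for $|\lambda-\lambda_0|\le r/2$.
\item[(ii)] Let $N,B\ge1$. Let $A_+$ and $A_-$ be holomorphic near the closure of $D(\lambda_0,1)$, and suppose that on this closed disc
$$
|A_\pm|\le\fe^N,\qquad \min(|A_+|,|A_-|)\le B/|\eta| .
$$
If $\rho=2^{-n}\le N^{-12}$, then one of $|A_+|$, $|A_-|$ is at most $6B/\rho$ on all of $D(\lambda_0,\rho)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On the circle $|\lambda-\lambda_0|=r'<r$ we have $|r'^2-(\lambda-\lambda_0)^2|=2r'|\eta|$. Apply the maximum principle to $(r'^2-(\lambda-\lambda_0)^2)A$ and let $r'\to r$.

(ii) The functions $f_\pm=\log^+(\rho|A_\pm|/2B)$ are subharmonic and lie between $0$ and $N$. Let $m_\pm(r)$ be their maxima over $|\lambda-\lambda_0|\le r$, and let $\rho\le r\le1$. On two thirds of the circle of radius $r$ we have $|\eta|\ge r/2$, and there $\min(f_+,f_-)=0$. So one of $f_\pm$ vanishes on at least one third of the circle. In the disc of radius $r/2$, the normalized Poisson kernel is at least $\frac13$. Hence $m_\pm(r/2)\le\frac89m_\pm(r)$ for that sign, and
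$$
m_+(r/2)\,m_-(r/2)\le\tfrac89\,m_+(r)\,m_-(r).
$$
Since $(8/9)^6<\frac12$, iteration gives $m_+(\rho)m_-(\rho)\le\rho^{1/6}N^2\le1$. One of the two factors is therefore at most $1$.
\end{proof}

\section{The linearized flow}\label{sec:lin}

We put $q=u/\sqrt2$, so that
\begin{equation}\label{q}
i\partial_tq+\partial_{xx}q=2|q|^2q.
\end{equation}
In this section and the next, $R,T\ge1$ and $q$ is a smooth solution with $\|q\|\le R$. We embed $q$ in the smooth family of solutions $q^\epsilon$ with data $q(0)+\epsilon h_0$, where $h_0$ is smooth and $\epsilon$ is real. A dot denotes $\partial_\epsilon$ at $\epsilon=0$, so $h=\dot q$ solves the linearized equation.

\subsection{Floquet solutions}
Equation \eqref{q} is equivalent to $U_t-V_x+[U,V]=0$, which is the compatibility condition of
\begin{equation}\label{lax}
\partial_x\psi=U\psi,\qquad \partial_t\psi=V\psi,
\end{equation}
where
$$
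U=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix},\qquad
V=\begin{pmatrix}-2i\lambda^2-i|q|^2&2\lambda q+iq_x\\ 2\lambda\bar q-i\bar q_x&2i\lambda^2+i|q|^2\end{pmatrix}.
$$
For $y\in\R$, let $\cT(t,x;y;\lambda)$ be the matrix solution of \eqref{lax} that equals $I$ at $(t,x)=(0,y)$. It is entire in $\lambda$ and has determinant one, so $|\cT^{-1}|=|\cT|$. The symmetries of $U$ and $V$ give
\begin{equation}\label{sym}
\cT(\lambda)^{-1}=\sigma_3\cT(\bar\lambda)^*\sigma_3 .
\end{equation}
They also show that if $(\psi_1,\psi_2)$ solves \eqref{lax} at $\bar\lambda$, then $(\bar\psi_2,\bar\psi_1)$ solves it at $\lambda$.

For a solution $\psi$, put $Q=|\psi_1|^2-|\psi_2|^2$. Then
\begin{equation}\label{Q}
\partial_xQ=2\eta|\psi|^2,\qquad \big|\partial_x|\psi|^2\big|\le2(|\eta|+|q|)|\psi|^2 .
\end{equation}
Let $\eta\ne0$. If $\psi\ne0$ is a Floquet solution, $\psi(x+2\pi)=z\psi(x)$, then
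$$
(|z|^2-1)Q(x)=2\eta\int_x^{x+2\pi}|\psi|^2\ne0 .
$$
The product of the two multipliers is one. Hence they are distinct, and $Q$ is positive for one Floquet solution and negative for the other. Since $V$ is periodic, a solution of \eqref{lax} that is Floquet at $t=0$ remains so, with the same multiplier.

We thus have two solutions of \eqref{lax},
$$
\psi=\psi_1\binom1w,\qquad \varphi=\varphi_2\binom{\tilde w}1,\qquad \psi_1(0,0)=\varphi_2(0,0)=1,
$$
where $w$ and $\tilde w$ are periodic in $x$ and $|w|,|\tilde w|<1$. They are holomorphic in $\lambda\in\C\setminus\R$ and smooth in $(t,x,\epsilon)$. By symmetry, $\tilde w(\lambda)=\overline{w(\bar\lambda)}$ and $\varphi_2(\lambda)=\overline{\psi_1(\bar\lambda)}$. So all our estimates for $w$ and $\psi_1$ also hold for $\tilde w$ and $\varphi_2$.

We write $\psi^+$ for the solution whose multiplier has modulus greater than one, and $\psi^-$ for the other. Thus $\psi^+=\psi$ if $\eta>0$, and $\psi^+=\varphi$ if $\eta<0$. By \eqref{Q}, $|\partial_xQ|\ge2|\eta||Q|$, so the multipliers satisfy
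\begin{equation}\label{mult}
|z_+|=|z_-|^{-1}\ge\fe^{2\pi|\eta|}.
\end{equation}

The first equation in \eqref{lax} gives
\begin{equation}\label{ric}
\partial_x\log\psi_1=-i\lambda+qw,\qquad \partial_xw=\bar q+2i\lambda w-qw^2 .
\end{equation}
In particular $a=\Pi_0(qw)$ does not depend on $t$, since the multiplier of $\psi$ is $\fe^{2\pi(a-i\lambda)}$. The second equation gives
$$
\partial_t\log\psi_1=-2i\lambda^2-i|q|^2+2\lambda qw+iq_xw .
$$
We average this over $[0,2\pi]$ and use
$$
\Pi_0(q_xw)=-\Pi_0(qw_x)=-M(q)-2i\lambda a+\Pi_0\big((qw)^2\big).
$$
Together with \eqref{ric}, this yields
\begin{equation}\label{log}
\begin{aligned}
\log\psi_1(t,x)={}&-i\lambda x+t\big(-2i\lambda^2-2iM(q)+4\lambda a\big)\\
&+i\int_0^t\Pi_0\big((qw)^2\big)\,dt'+\ell(t,x)-\ell(0,0),
\end{aligned}
\end{equation}
where $\ell(t,x)=\frac1{2\pi}\int_0^{2\pi}\int_{x'}^x(qw)(t,x'')\,dx''\,dx'$.

\begin{lemma}\label{lem:w}
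Let $\eta\ne0$ and $\beta=R|\eta|^{-1}+|\eta|^{-1/2}$. Then, at every point $(t,x)$,
$$
\frac1{|1-w\tilde w|}\lesssim1+\frac{R^2}{|\eta|},\qquad |\dot w|\lesssim\beta\|\dot q(t)\|,\qquad |w|\lesssim\beta R .
$$
\end{lemma}

\begin{proof}
Fix $t$ and let $\eta>0$. For $\eta<0$, integrate from $+\infty$ instead of $-\infty$. Put $d=\min(R^{-2},\eta^{-1})$. On an interval $J$ of length $d$ we have $\int_J(\eta+|q|)\le2$. By \eqref{Q}, the values of $|\psi|$ on $J$ are therefore comparable. Moreover, $\psi$ decays exponentially at $-\infty$, so $Q(x)=2\eta\int_{-\infty}^x|\psi|^2$. Hence
$$
2|1-w\tilde w|\ge1-|w|^2\ge Q/|\psi|^2\gtrsim\eta d,
$$
which is the first bound.

Differentiating \eqref{ric} in $\epsilon$, we find $\partial_x(\psi_1^2\dot w)=\overline{\dot q}\,\psi_1^2-\dot q\,\psi_2^2$. On each interval $J$ as above, $\int_J|\dot q||\psi|^2\lesssim d^{-1/2}\|\dot q\|\int_J|\psi|^2$. Summing over such intervals,
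$$
|\psi_1^2\dot w|(x)\le\int_{-\infty}^x|\dot q||\psi|^2\lesssim\frac{\|\dot q\|}{d^{1/2}\eta}\,Q(x)\le\beta\|\dot q\|\,|\psi_1(x)|^2 .
$$
This proves the second bound. Its proof applies to any smooth family of potentials of norm at most $R$. Integrating it along the family $\epsilon q(t)$, $0\le\epsilon\le1$, gives the third bound.
\end{proof}

\subsection{The choice of the initial point}
Let $K_0$ be a large absolute constant. In the rest of this section we assume
\begin{equation}\label{K}
K\ge K_0(R^8+T).
\end{equation}
The following lemma is the heart of the paper.

\begin{lemma}\label{lem:key}
Let $t\in[0,T]$, $x\in[0,2\pi]$ and $\lambda_0\in[-2K,2K]$. Then there exists $y\in\R$ with $|y|\lesssim K^7$ such that
$$
|\cT(t,x;y;\lambda)|\lesssim K^{109}\qquad\text{for }|\lambda-\lambda_0|\le\tfrac14K^{-108}.
$$
\end{lemma}

\begin{proof}
Throughout the proof $\lambda\in D(\lambda_0,2)$, and $|y|\le Y:=2\pi\lceil K^7\rceil$.

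\smallskip\noindent
\textit{Step 1. Two parts of $\cT$ that are not large at the same point.}
For $\eta\ne0$, let $E_\pm(t,x)$ be the projection onto $\psi^\pm(t,x)$ along $\psi^\mp(t,x)$. By Lemma \ref{lem:w},
\begin{equation}\label{E}
|E_+|=|E_-|=\frac{|\psi|\,|\varphi|}{|\det(\psi,\varphi)|}\le\frac2{|1-w\tilde w|}\lesssim\frac{R^2}{|\eta|}.
\end{equation}
Write $\cT=G_++G_-$ with $G_\pm=\cT E_\pm(0,y)$. Then
\begin{equation}\label{G}
|G_\pm|=\frac{|\psi^\pm(t,x)|}{|\psi^\pm(0,y)|}\,|E_\pm(0,y)|.
\end{equation}
Since $\det(\psi,\varphi)$ does not depend on $(t,x)$, we get $|G_+||G_-|=|E_+(t,x)||E_+(0,y)|$. Thus
\begin{equation}\label{min}
\min(|G_+|,|G_-|)\lesssim R^2/|\eta| .
\end{equation}

By \eqref{log} and $|w|<1$, we have $|\psi^\pm(t,x)|\le\fe^{CK^3}$. By \eqref{ric}, $|\psi^\pm(0,y)|\ge\fe^{-CK(1+|y|)}$. Therefore
\begin{equation}\label{crude}
|G_\pm|\le\fe^{CK^8}/|\eta| .
\end{equation}
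At the endpoints $y=\pm Y$, which are multiples of the period, \eqref{mult} and \eqref{G} give
\begin{equation}\label{ends}
|G_\pm|\lesssim\fe^{CK^3-|\eta|Y}R^2/|\eta|\qquad\text{for }y=\pm Y .
\end{equation}

\smallskip\noindent
\textit{Step 2. Removing the singularity on the real axis.}
Put
$$
W=\begin{pmatrix}0&\tilde w\\ w&0\end{pmatrix},\qquad \cH=i(E_+-E_-)\sigma_3 .
$$
For $\pm\eta>0$ we have $E_+-E_-=\pm(I+W)\sigma_3(I+W)^{-1}$. Since $\sigma_3W=-W\sigma_3$, it follows that
$$
\cH=\pm i(I+W)(I-W)^{-1}.
$$
Now $|W|<1$ and $W(\bar\lambda)=W(\lambda)^*$. So $\cH$ has nonnegative imaginary part in the upper half-plane, and $\cH(\bar\lambda)=\cH(\lambda)^*$. By the Herglotz representation \cite[Section 5]{GT}, there are a nonnegative matrix measure $\nu_{t,x}$ and Hermitian matrices $H_0$ and $H_1\ge0$ such that
$$
\cH(t,x;\lambda)=H_0+H_1\lambda+\int_\R\Big(\frac1{\xi'-\lambda}-\frac{\xi'}{1+\xi'^2}\Big)\,d\nu_{t,x}(\xi').
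$$
Let $J=(\lambda_0-2,\lambda_0+2)$. Taking $\lambda=\lambda_0+i$ and using \eqref{E}, we obtain
\begin{equation}\label{nu}
\tr\nu_{t,x}(J)\lesssim R^2 .
\end{equation}
The same holds at the point $(0,y)$. If $B_1,B_2$ are entire matrix functions, the representation also shows that
\begin{equation}\label{hol}
B_1(\lambda)\cH(0,y;\lambda)B_2(\lambda)-\int_J\frac{B_1(\xi')\,d\nu_{0,y}(\xi')\,B_2(\xi')}{\xi'-\lambda}
\end{equation}
extends holomorphically to $D(\lambda_0,2)$. Indeed, difference quotients of entire functions are entire.

We have $E_\pm(t,x)=\cT E_\pm(0,y)\cT^{-1}$. By \eqref{sym}, this gives
$$
\cH(t,x;\lambda)=\cT(\lambda)\cH(0,y;\lambda)\cT(\bar\lambda)^* .
$$
From \eqref{hol} and the Stieltjes inversion formula, $d\nu_{t,x}=\cT\,d\nu_{0,y}\,\cT^*$ on $J$. For a matrix $B\ge0$ we have $|\cT B|\le(\tr\cT B\cT^*)^{1/2}(\tr B)^{1/2}$. So the Cauchy--Schwarz inequality and \eqref{nu} show that the measure $\cT\,d\nu_{0,y}$ has total variation $O(R^2)$ on $J$. Consequently
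\begin{equation}\label{Gamma}
\Gamma(\lambda)=-\frac i2\int_J\frac{\cT(\xi')\,d\nu_{0,y}(\xi')}{\xi'-\lambda}\,\sigma_3
\qquad\text{satisfies}\qquad |\Gamma|\lesssim R^2/|\eta| .
\end{equation}
Since $G_\pm=\frac12\cT\mp\frac i2\cT\cH(0,y)\sigma_3$, it follows from \eqref{hol} that
$$
A_\pm=G_\pm\mp\Gamma
$$
extend holomorphically to $D(\lambda_0,2)$.

\smallskip\noindent
\textit{Step 3. An alternative.}
By \eqref{crude}, \eqref{Gamma} and Lemma \ref{lem:complex}(i), we have $|A_\pm|\le\fe^{K^9}$ for $|\lambda-\lambda_0|\le1$. By \eqref{min} and \eqref{Gamma}, $\min(|A_+|,|A_-|)\lesssim R^2/|\eta|$. Let $\rho$ be the power of two in $(\frac12K^{-108},K^{-108}]$. Lemma \ref{lem:complex}(ii), with $N=K^9$, shows that for one of the two signs
\begin{equation}\label{alt}
|A_\pm|\lesssim R^2/\rho\qquad\text{on }D(\lambda_0,\rho).
\end{equation}

We claim that for $y=Y$, \eqref{alt} holds with the plus sign. By \eqref{ends}, \eqref{Gamma} and Lemma \ref{lem:complex}(i), we have $|A_+|\le\fe^{CK^3}$ on $D(\lambda_0,1)$. Also, $|A_+|\le CR^2K^4$ outside a strip $|\eta|\le CK^{-4}$. So the subharmonic function $\log^+(|A_+|/CR^2K^4)$ is $O(K^3)$, and it is supported in this strip. Its mean over any disc of radius $\frac12$ contained in $D(\lambda_0,1)$ is $O(K^{-1})$. Hence $|A_+|\lesssim R^2K^4$ on $D(\lambda_0,\frac12)$, which proves the claim. In the same way, for $y=-Y$, \eqref{alt} holds with the minus sign.

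\smallskip\noindent
\textit{Step 4. Conclusion.}
For a large absolute constant $C_1$, define
$$
\mathcal Y_\pm=\big\{y\in[-Y,Y]:\ |G_\pm|\le C_1R^2/|\eta|\ \text{ on }D(\lambda_0,\rho)\setminus\R\big\}.
$$
These sets are closed, because $G_\pm$ is continuous in $y$ for each nonreal $\lambda$. By Step 3 and \eqref{Gamma}, they cover $[-Y,Y]$, and $\pm Y\in\mathcal Y_\pm$. An interval is connected, so they have a common point $y$. For this $y$ we have $|\cT|\le2C_1R^2/|\eta|$ on $D(\lambda_0,\rho)$. Since $\cT$ is entire, Lemma \ref{lem:complex}(i) gives $|\cT|\lesssim R^2/\rho\lesssim K^{109}$ for $|\lambda-\lambda_0|\le\rho/2$.
\end{proof}

\subsection{The Fourier coefficients of the linearized solution}

\begin{lemma}\label{lem:coef}
Let $X_0=\|h(0)\|$ and $X=\sup_{[0,T]}\|h(t)\|$. If $K$ satisfies \eqref{K}, then
$$
|\hat h_k(t)|\lesssim K^\kappa X_0+TR^2K^{-1/4}X\qquad\text{for all }k\in\Z,\ t\in[0,T].
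$$
\end{lemma}

\begin{proof}
The Galilean transformation $q\mapsto\fe^{-ikx-ik^2t}q(t,x+2kt)$ is linear, preserves \eqref{q} and the $L^2$ norm, and moves the frequency $k$ to $0$. So we may take $k=0$. Fix $t\in[0,T]$ and $x\in[0,2\pi]$.

Let $F=(\psi,\varphi)=(I+W)\fe^{\Theta}$, where $\Theta=\operatorname{diag}(\log\psi_1,\log\varphi_2)$. The matrix
\begin{equation}\label{Lam}
\Lambda=\dot FF^{-1}=\big(\dot W+(I+W)\dot\Theta\big)(I+W)^{-1}
\end{equation}
is holomorphic in $\C\setminus\R$. Differentiating $F(t,x)=\cT F(0,y)$ gives \eqref{main-id} for every fixed $y$. We bound $\Lambda(t,x)$ in two ways.

\smallskip\noindent
\textit{A bound for large $\lambda$.}
By Lemma \ref{lem:w}, $\|\partial_\epsilon(qw)\|\lesssim R\beta\|h\|$ at each time. In \eqref{log}, the quantities $M(q)$ and $a$ are conserved, so their derivatives in $\epsilon$ can be computed at time zero. Hence
$$
|\dot\Theta(t,x)|\lesssim TR^2\beta X+TR(1+|\lambda|\beta)X_0 .
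$$
Moreover $|(I+W)^{-1}|\lesssim1+R^2/|\eta|$. For $|\lambda|\le2K$ we have
$$
\eta^2(1+R^2/|\eta|)\beta=(|\eta|+R^2)(R+|\eta|^{1/2})\lesssim K^{3/2}.
$$
So \eqref{Lam} gives
\begin{equation}\label{outer}
\eta^2|\Lambda(t,x)|\lesssim TR^2K^{3/2}X+TRK^{5/2}X_0,\qquad |\lambda|\le2K .
\end{equation}

\smallskip\noindent
\textit{A bound near the real axis.}
Put $r=\frac18K^{-108}$. For $j\in\Z$ with $|jr|\le2K$, let $y_j$ be the point given by Lemma \ref{lem:key} for $\lambda_0=jr$. Let $\Lambda_j$ be the entire function $\dot\cT\cT^{-1}$, with $y=y_j$ held fixed. By \eqref{ric}, $|\dot\Theta(0,y_j)|\lesssim(1+|y_j|)R\beta X_0$. Hence $\eta^2|\Lambda(0,y_j)|\lesssim K^\kappa X_0$ for $|\eta|\le1$. Now \eqref{main-id} and Lemma \ref{lem:key} give
\begin{equation}\label{inner}
\eta^2|\Lambda(t,x)-\Lambda_j|\lesssim K^\kappa X_0,\qquad |\lambda-jr|\le2r .
\end{equation}

\smallskip\noindent
\textit{The Cauchy formula.}
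For $\theta\in C_c^\infty(\R)$, put $\theta^\sharp(\lambda)=\theta(\xi)+i\eta\theta'(\xi)-\frac12\eta^2\theta''(\xi)$. Then $\db\theta^\sharp=-\frac14\eta^2\theta'''(\xi)$. Fix smooth functions $\theta_0,\theta_1$ supported in $[-1,1]$, with $\theta_0=1$ on $[-\frac12,\frac12]$ and $\sum_j\theta_1(\xi-j)=1$. Define
$$
\chi(\lambda)=\theta_0^\sharp(\lambda/K)\,\theta_0(\eta/K),\qquad
\chi_j(\lambda)=\chi(\lambda)\,\theta_1^\sharp(\lambda/r-j)\,\theta_0(\eta/r).
$$
Then
$$
|\db\chi|\lesssim\eta^2K^{-3},\qquad |\db\chi_j|\lesssim\eta^2r^{-3}.
$$
The function $\db\chi$ is supported in $K/2\le|\lambda|\le2K$. The function $\chi_j$ is supported in $|\lambda-jr|\le2r$, and it vanishes identically unless $|jr|\le2K$.

The function $\chi-\sum_j\chi_j=\chi\cdot(1-\theta_0(\eta/r))$ has compact support in $\C\setminus\R$, and it equals one at $\lambda_*=iK^{1/4}$. We apply the Cauchy--Pompeiu formula to its product with $\Lambda=\Lambda(t,x)$. Since $\Lambda_j/(\lambda-\lambda_*)$ is holomorphic near the support of $\chi_j$, its integral against $\db\chi_j$ vanishes. Therefore
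$$
\pi\Lambda(\lambda_*)=-\iint\frac{\Lambda\,\db\chi}{\lambda-\lambda_*}\,d\xi\,d\eta
+\sum_j\iint\frac{(\Lambda-\Lambda_j)\,\db\chi_j}{\lambda-\lambda_*}\,d\xi\,d\eta .
$$
All these integrals converge absolutely. We use \eqref{outer} in the first one and \eqref{inner} in the others, whose number is $O(K/r)$. This gives
\begin{equation}\label{star}
|\Lambda(t,x;\lambda_*)|\lesssim K^\kappa X_0+TR^2K^{-1/2}X .
\end{equation}

\smallskip\noindent
\textit{Recovering $\hat h_0$.}
Since $\dot\psi=\Lambda\psi$, we have $\dot w=(-w,1)\,\Lambda\,(1,w)^{\mathsf T}$, so $|\dot w|\le2|\Lambda|$. Averaging the second equation in \eqref{ric} and differentiating in $\epsilon$, we get
$$
\Pi_0\bar h=-2i\lambda\,\Pi_0\dot w+\Pi_0\big(hw^2+2qw\dot w\big).
$$
At $\lambda=\lambda_*$, Lemma \ref{lem:w} and \eqref{K} give $|w|^2\lesssim R^2K^{-1/4}$. Hence
$$
|\hat h_0(t)|\lesssim K^{1/4}\sup_x|\Lambda(t,x;\lambda_*)|+R^2K^{-1/4}X,
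$$
and \eqref{star} completes the proof.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

It is convenient to remove the mass from the phase. Let $p^\epsilon=\fe^{4itM(q^\epsilon)}q^\epsilon$ and $p=p^0$, and put
\begin{equation}\label{g}
g=\dot p=\fe^{4itM(q)}\big(h+4it\dot Mq\big),\qquad \dot M=2\re\Pi_0\big(\overline{q(0)}\,h_0\big).
\end{equation}
Then
$$
i\partial_t\hat p_k=k^2\hat p_k-2|\hat p_k|^2\hat p_k+2\sum_{\Omega\ne0}\hat p_{k_1}\overline{\hat p_{k_2}}\hat p_{k_3},
$$
where the sum is over $k=k_1-k_2+k_3$. Hence $i\partial_tg=\cL g$, where
\begin{equation}\label{L}
\widehat{(\cL g)}_k=k^2\hat g_k-4|\hat p_k|^2\hat g_k-2\hat p_k^2\,\overline{\hat g_k}
+\sum_{\Omega\ne0}\big(4\hat p_{k_1}\overline{\hat p_{k_2}}\hat g_{k_3}+2\hat p_{k_1}\overline{\hat g_{k_2}}\hat p_{k_3}\big).
\end{equation}
Let $\cU(t,t')$ be the real-linear solution operator of this equation.

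All the cubic terms above have the form $\cN_\mu$ with $\mu$ bounded. Let $\delta=cR^{-64}$, with $c>0$ small depending on the Sobolev index $s$, and let $I=[t_0,t_1]$ have length at most $\delta$. Lemma \ref{lem:X} and the usual contraction argument give
\begin{equation}\label{loc1}
\|p\|_{X^{0,b}(I)}\lesssim R,\qquad \|p\|_{X^{s,b}(I)}\lesssim\|p(t_0)\|_{H^s}\quad(s\ge0).
\end{equation}
In the same way, every smooth solution of $i\partial_tG=\cL G+f$ satisfies
\begin{equation}\label{loc2}
\|G\|_{X^{0,b}(I)}\lesssim\|G(t_0)\|+\|f\|_{X^{0,-7/16}(I)} .
\end{equation}
Any subinterval of $[0,T]$ can be divided into $O(TR^{64})$ such intervals.

\subsection{The estimate in $L^2$}
Put
$$
X_0=\|g(0)\|,\qquad X=\sup_{[0,T]}\|g(t)\|,\qquad Z=\sup_{[0,T]}\sup_k|\hat g_k(t)| .
$$
These numbers are finite, since $g$ is smooth. By \eqref{g}, $\|g-\fe^{4itM(q)}h\|\lesssim TR^2X_0$. So Lemma \ref{lem:coef} gives, under \eqref{K},
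\begin{equation}\label{Z}
Z\lesssim K^\kappa X_0+TR^2K^{-1/4}X .
\end{equation}

From \eqref{L},
$$
\frac d{dt}\sum_k|\hat g_k|^2=2\im\Big[-2\sum_k\hat p_k^2\,\overline{\hat g_k}^{\,2}
+\sum_k\sum_{\Omega\ne0}\big(4\hat p_{k_1}\overline{\hat p_{k_2}}\hat g_{k_3}+2\hat p_{k_1}\overline{\hat g_{k_2}}\hat p_{k_3}\big)\overline{\hat g_k}\Big].
$$
Let $N\ge1$. The first sum is $O(R^2Z^2)$. In the second we distinguish two cases.

Case 1, $0<|\Omega|\le N$. The pair $(k-k_1,k-k_3)$ takes $O(N^2)$ values. For each of them, we bound the two factors $\hat g$ by $Z$ and sum over $k$ by the Cauchy--Schwarz inequality. The total is $O(N^2R^2Z^2)$.

Case 2, $|\Omega|>N$. Here $1\le N^{-1/16}\langle\Omega\rangle^{1/16}$. We integrate over an interval $I$ as above, and apply Lemma \ref{lem:X} to the four factors multiplied by $1_I$. By \eqref{loc1} and \eqref{loc2}, the integral is $O(N^{-1/16}R^2X^2)$.

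Combining the two cases, we obtain
$$
X^2\le X_0^2+CTN^2R^2Z^2+CTR^{66}N^{-1/16}X^2 .
$$
We choose $N=(2CTR^{66})^{16}$ and absorb the last term. Together with \eqref{Z}, this gives
$$
X\le C(RT)^{\kappa}\big(K^\kappa X_0+K^{-1/4}X\big),
$$
with constants independent of $K$. Now we take $K=C'(RT)^{\kappa'}$, with $C'$ and $\kappa'$ so large that \eqref{K} holds and the last term can be absorbed. Then $X\le C(RT)^\kappa X_0$. The equation for $p$ is autonomous, so we may start from any time. Thus
\begin{equation}\label{L2}
\|\cU(t,t')\|_{L^2\to L^2}\le C(RT)^\kappa,\qquad 0\le t'\le t\le T .
\end{equation}

\subsection{The estimate in other norms}
Let $s>0$ or $s=-\frac1{16}$, and put $R_s=R+\sup_{[0,T]}\|p(t)\|_{H^s}$. We claim that
\begin{equation}\label{Hs}
\|g(t)\|_{H^s}\le C(R_sT)^\kappa\|g(0)\|_{H^s},\qquad 0\le t\le T .
\end{equation}
For $N\ge1$, define $G$ by $\hat G_k=(N+|k|)^s\hat g_k$. This weight commutes with the diagonal terms in \eqref{L}. So $i\partial_tG=\cL G+f$, where
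$$
f=4\,\cN_{\mu_3}(p,p,G)+2\,\cN_{\mu_2}(p,G,p),\qquad
\mu_j=1_{\Omega\ne0}\Big[\Big(\frac{N+|k|}{N+|k_j|}\Big)^s-1\Big].
$$
With $d_j=\big||k|-|k_j|\big|$, we have $|\mu_j|\le(1+d_j/N)^{|s|}-1$. Put $\vartheta=\min(|s|,1)$.

If $s>0$, let $k',k''$ be the frequencies of the two factors $p$. Then $d_j\le|k'|+|k''|$, so
$$
|\mu_j|\lesssim N^{-\vartheta}\big(\langle k'\rangle^s+\langle k''\rangle^s\big).
$$
If $s=-\frac1{16}$, note that $k-k_2=(k-k_1)+(k-k_3)$. For $\Omega\ne0$ this gives $d_j\le|k-k_j|\le|\Omega|$, so
$$
|\mu_j|\le N^{-\vartheta}|\Omega|^{1/16}.
$$
In both cases, Lemma \ref{lem:X}(ii) and \eqref{loc1} yield
$$
\|f\|_{X^{0,-7/16}(I)}\lesssim N^{-\vartheta}R_s^2\,\|G\|_{X^{0,b}(I)} .
$$
Suppose that $N^{-\vartheta}R_s^2$ is small. Then \eqref{loc2} gives $\|G\|_{X^{0,b}(I)}\lesssim\|G(t_0)\|$. Applying \eqref{loc2} once more, to $G-\cU(\cdot,t_0)G(t_0)$, we get
$$
\|G(t_1)-\cU(t_1,t_0)G(t_0)\|\lesssim N^{-\vartheta}R_s^2\,\|G(t_0)\| .
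$$
We propagate these differences by \eqref{L2} and sum over the intervals:
$$
\sup_{[0,T]}\|G\|\le C(RT)^\kappa\Big(\|G(0)\|+TR^{64}N^{-\vartheta}R_s^2\sup_{[0,T]}\|G\|\Big).
$$
For $N=C'(R_sT)^{\kappa'}$, with $C'$ and $\kappa'$ large, the last term is absorbed. Since $\langle k\rangle\le N+|k|\le2N\langle k\rangle$, this proves \eqref{Hs}.

\subsection{End of the proof}
By the symmetry $u(t)\mapsto\bar u(-t)$, it is enough to consider $t\ge0$. By density and the continuity of the flow, it is enough to consider smooth data. We join $u_0$ to $v_0$ by a segment, which stays in the ball of radius $R$, and integrate the derivative of the flow along it. The derivative of $\Phi_t$ is $h_0\mapsto h(t)$, and that of $\widetilde\Phi_t$ is $h_0\mapsto g(t)$.

For $s=-\frac1{16}$ we have $R_s\lesssim R$, so \eqref{Hs} gives \eqref{lip-neg}. For $s\ge0$, \eqref{g}, \eqref{L2} and \eqref{Hs} give
\begin{equation}\label{hs}
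\|h(t)\|_{H^s}\le C(R_sT)^\kappa\|h(0)\|_{H^s},
\end{equation}
where $R_0=R$. This proves \eqref{lip} for $s=0$. For $s>0$ it remains to show that
\begin{equation}\label{apriori}
\sup_{[0,T]}\|q(t)\|_{H^s}\le C(RT)^\kappa\qquad\text{if }\|q(0)\|_{H^s}\le R .
\end{equation}
For $s=0$ this is the conservation of mass. For $0<s<1$, apply \eqref{lip} in $L^2$ to a solution and its translates, and use
$$
\|f\|_{H^s}^2\sim\|f\|^2+\int_0^1\|f(\cdot+y)-f\|^2\,y^{-1-2s}\,dy .
$$
Finally, if \eqref{apriori} holds for some $s\ge0$, then \eqref{hs} with $h=\partial_xq$ gives it for $s+1$. So it holds for all $s\ge0$, and the theorem is proved. \qed

\section{Further discussion on the numerical schemes}\label{sec:num}

We begin with the classical telescoping argument, which now carries a polynomial constant.

\begin{lemma}\label{lem:fan}
Let $s\ge0$, $B,T\ge1$ and $t_n\le T$. Suppose that $u_0$, the functions $u^0,\dots,u^n$, and $\Phi_\tau u^0,\dots,\Phi_\tau u^{n-1}$ all have $H^s$ norm at most $B$. Then
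$$
\|u(t_n)-u^n\|_{H^s}\le C(BT)^\kappa\Big(\|u_0-u^0\|_{H^s}+\sum_{j=0}^{n-1}\|u^{j+1}-\Phi_\tau u^j\|_{H^s}\Big).
$$
\end{lemma}

\begin{proof}
Write
$$
u^n-u(t_n)=\Phi_{t_n}u^0-\Phi_{t_n}u_0+\sum_{j=0}^{n-1}\big(\Phi_{t_n-t_{j+1}}u^{j+1}-\Phi_{t_n-t_{j+1}}\Phi_\tau u^j\big),
$$
and apply \eqref{lip} to each difference.
\end{proof}

\subsection{The proof of Theorem \ref{thm:WY}}
Let $B=1+\sup_{[0,T]}\|u(t)\|_{H^\gamma}$. By \eqref{lip} with $v_0=0$, we have $B\le C(RT)^\kappa$. We may therefore assume that $\tau B^2$ is small. In this proof, remainders are measured in $H^\gamma$.

Let $\|f\|_{H^\gamma}\le B$. Since $H^\gamma$ is an algebra, $\|\Phi_tf\|_{H^\gamma}\le2B$ on $[0,\tau]$, and $\Phi_\tau f=\fe^{i\tau\partial_x^2}f+O(\tau B^3)$. Let $\Psi_f$ denote the map \eqref{WY} with $M(f),P(f)$ in place of $M_0,P_0$. The local error estimate of \cite[Section 3 and Lemma 2.2]{WY} states that
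\begin{equation}\label{local}
\Psi_f(f)=\Phi_\tau f+O(\tau^2B^5).
\end{equation}
The power of $B$ is read off from the remainder found there. It consists of a quintic term from Duhamel's formula, the Taylor remainder of $\fe^{-2i\tau(M(f)+P(f)\partial_x^{-1})}f$, and two cubic terms. The latter have symbols $O(\tau^2|k_2k_3|)$ for $k=0$ and $O(\tau^2|k_1k_2k_3|/|k|)$ for $k\ne0$.

The scheme keeps the initial values $M_0,P_0$, so we must account for their drift. Put
$$
A_f=(M_0-M(f))(1-\Pi_0)+(P_0-P(f))\,\partial_x^{-1}.
$$
Since $P$ is purely imaginary, $A_f$ is a Fourier multiplier with a real symbol, of size $O(B^2)$. Expanding the first term of \eqref{WY}, we find
$$
\Psi(f)=\Psi_f(f)-2i\tau\,\fe^{i\tau\partial_x^2}A_ff+O(\tau^2B^5).
$$
With \eqref{local}, this gives
\begin{equation}\label{local2}
\Psi(f)=\fe^{-2i\tau A_f}\Phi_\tau f+O(\tau^2B^5).
\end{equation}

Suppose that $\|u^j\|_{H^\gamma}\le B$ for all $j<n$, where $t_n\le T$. Both $\fe^{-2i\tau A_f}$ and $\Phi_\tau$ preserve $M$ and $P$. By \eqref{local2}, these two quantities change by $O(\tau^2B^6)$ in each step. So $A_{u^j}$ has norm $O(T\tau B^6)$, and \eqref{local2} gives
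$$
\|u^{j+1}-\Phi_\tau u^j\|_{H^\gamma}\lesssim T\tau^2B^7,\qquad j<n .
$$
It also gives $\|u^n\|_{H^\gamma}\le3B$. By Lemma \ref{lem:fan},
$$
\|u(t_n)-u^n\|_{H^\gamma}\le C(BT)^\kappa T^2B^7\tau\le C(RT)^{\kappa}\tau .
$$
The right side is at most $1$ by the assumption on $\tau$. Hence $\|u^n\|_{H^\gamma}\le B$, and the theorem follows by induction. \qed

\subsection{The proof of Theorem \ref{thm:split}}
Let $\Phi^N_t$ be the flow of the collocation system
$$
i\partial_tv+\partial_{xx}v=I_N(|v|^2v)
$$
on trigonometric polynomials of degree at most $N$. If $x_j$ are the grid points, this flow conserves $\|v\|$ and
$$
\mathcal E(v)=\|\partial_xv\|^2+\frac{\pi}{2N+1}\sum_j|v(x_j)|^4 .
$$
The scheme \eqref{split} is the Lie splitting of this system. Both of its substeps preserve $\|v\|$, so $\|u^n\|\le R$.

On the ball $\|v\|\le R$ we have $\|v\|_{L^\infty}^2\lesssim NR^2\le N^2$. By the discrete Parseval identity, the two vector fields have size $O(N^2R)$ and Lipschitz constant $O(N^2)$ there, and $\mathcal E$ has Lipschitz constant $O(N^2R)$. Therefore
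$$
\|u^{n+1}-\Phi^N_\tau u^n\|\lesssim\tau^2N^4R,\qquad |\mathcal E(u^{n+1})-\mathcal E(u^n)|\lesssim\tau^2N^7 .
$$
Since $T\tau N^7\le1$, it follows that $\mathcal E(u^n)\lesssim R^4$ for $t_n\le T$. Hence $v(t)=\Phi^N_tu^n$ satisfies $\|v\|_{H^1}\lesssim R^2$. By the conservation of the energy of \eqref{model}, $\|\Phi_tu^n\|_{H^1}\lesssim R^{5/2}$. Both functions are thus $O(N)$ in $L^\infty$.

The function $v$ solves \eqref{model} up to the error $(I_N-1)(|v|^2v)$, whose $L^2$ norm is
$$
O(N^{-1}\|v\|_{H^1}^3)=O(N^{-1}R^6).
$$
Since $\tau N^2\le1$, Gronwall's inequality over one step gives $\|\Phi^N_\tau u^n-\Phi_\tau u^n\|\lesssim\tau N^{-1}R^6$. Altogether,
$$
\|u^{n+1}-\Phi_\tau u^n\|\lesssim\tau N^{-1}R^6,\qquad \|u_0-u^0\|\le RN^{-1}.
$$
Lemma \ref{lem:fan}, with $s=0$ and $B=R$, finishes the proof. \qed

\subsection{The proofs of Corollaries \ref{cor:semi} and \ref{cor:neg}}
If $v$ solves \eqref{semi}, then $u(t,x)=\sqrt2\,\hbar^{-1}v(2t/\hbar,x)$ solves \eqref{model}. The same change of variables relates the split-step methods for the two equations. The first statement of Corollary \ref{cor:semi} is therefore \eqref{lip} with $s=0$ and $R=2A/\hbar$.

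For the second statement, apply Theorem \ref{thm:split} with $R=2A/\hbar^2$. Take $N$ of size $C(RT)^\kappa/\varepsilon$, with $\kappa\ge2$. Take the largest step $\tau\le T^{-1}N^{-7}$ that divides the rescaled final time $\hbar T/2$. There are $O(T^2N^7)$ steps, and each costs $O(N\log N)$ operations. This proves Corollary \ref{cor:semi}.

Now let $u_0\in H^{-\alpha}$, and allow the constants to depend on $T$ and $\|u_0\|_{H^{-\alpha}}$. Let $\kappa$ be the exponent in \eqref{lip-neg}, and put $\alpha_0=1/(32(\kappa+1))$. For $L\le L'\le2L$,
$$
\|\Pi_{L'}u_0\|\lesssim L^\alpha,\qquad \|\Pi_{L'}u_0-\Pi_Lu_0\|_{H^{-1/16}}\lesssim L^{\alpha-1/16}.
$$
By \eqref{lip-neg},
$$
\sup_{[0,T]}\big\|\widetilde\Phi_t\Pi_{L'}u_0-\widetilde\Phi_t\Pi_Lu_0\big\|_{H^{-1/16}}\lesssim L^{\alpha\kappa+\alpha-1/16}\le L^{-1/32}.
$$
Summing over dyadic scales, we see that the limit $u$ exists, and that it is within $CL^{-1/32}$ of $\widetilde\Phi_t\Pi_Lu_0$ in $C([0,T];H^{-1/16})$.

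For large $L$ we have $\|\Pi_Lu_0\|_{H^1}\le L^2$. We apply Theorem \ref{thm:split} with $R=L^2$ and $N=L^m$. If $m$ is a large enough absolute constant, it gives $\|\Phi_{t_n}\Pi_Lu_0-u^n\|\lesssim L^{-1}$. Multiplying by the phase $\fe^{2it_nM(\Pi_Lu_0)}$ proves Corollary \ref{cor:neg}. \qed

\section{Conclusion}\label{sec:con}

We proved that the defocusing cubic Schr\"odinger flow on $\T$ amplifies perturbations at most polynomially, both in time and in the size of the data, in every $H^s$ with $s\ge0$. The proof rests on the choice of an initial point for which the transfer matrix is polynomially bounded. The result removes the exponential factor from the step that sums local errors. This gave long-time estimates for large data, a polynomial cost in the semiclassical regime beyond wave breaking, and an algebraic rate of convergence for some data below $L^2$.

The argument uses both the integrability of the equation and the defocusing sign, and by Remark \ref{rem:sharp} the sign cannot be dropped. It does not give realistic exponents, so the conditions on $\tau$ and $N$ are not meant as practical guidance. We expect that the factor $T^\kappa$ in \eqref{lip} can be replaced by $T$, still with a constant polynomial in $R$, but we have not proved this.

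\begin{thebibliography}{99}

\bibitem{ACD} {\sc Y. Alama Bronsard, X. Chen, M. Dolbeault}, Spectrally accurate fully discrete schemes for some nonlocal and nonlinear integrable PDEs via explicit formulas, arXiv:2412.13480.

\bibitem{ACF} {\sc H. W. Alt, L. A. Caffarelli, A. Friedman}, Variational problems with two phases and their free boundaries, Trans. Amer. Math. Soc. 282 (1984), pp. 431--461.

\bibitem{BCF} {\sc W. Bao, Y. Cai, Y. Feng}, Improved uniform error bounds of the time-splitting methods for the long-time (nonlinear) Schr\"odinger equation, Math. Comp. 92 (2023), pp. 1109--1139.

\bibitem{BJM} {\sc W. Bao, S. Jin, P. A. Markowich}, Numerical study of time-splitting spectral discretizations of nonlinear Schr\"odinger equations in the semiclassical regimes, SIAM J. Sci. Comput. 25 (2003), pp. 27--64.

\bibitem{Bo} {\sc J. Bourgain}, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations, Geom. Funct. Anal. 3 (1993), pp. 107--156.

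\bibitem{BS} {\sc Y. Bruned, K. Schratz}, Resonance-based schemes for dispersive equations via decorated trees, Forum Math. Pi 10 (2022), e2.

\bibitem{CLWY} {\sc J. Cao, B. Li, Y. Wu, F. Yao}, Resonance-preserving frequency-splitting method for the nonlinear Schr\"odinger equation below $H^1$, arXiv:2612.08771.

\bibitem{Carles} {\sc R. Carles}, On Fourier time-splitting methods for nonlinear Schr\"odinger equations in the semiclassical limit, SIAM J. Numer. Anal. 51 (2013), pp. 3232--3258.

\bibitem{CS} {\sc R. Carles, C. Su}, Scattering and uniform in time error estimates for splitting method in NLS, Found. Comput. Math. 24 (2024), pp. 683--722.

\bibitem{CKSTT} {\sc J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao}, Almost conservation laws and global rough solutions to a nonlinear Schr\"odinger equation, Math. Res. Lett. 9 (2002), pp. 659--682.

\bibitem{DZ} {\sc P. Deift, X. Zhou}, A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation, Ann. of Math. 137 (1993), pp. 295--368.

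\bibitem{FMS} {\sc Y. Feng, G. Maierhofer, K. Schratz}, Long-time error bounds of low-regularity integrators for nonlinear Schr\"odinger equations, Math. Comp. 93 (2024), pp. 1569--1598.

\bibitem{GL} {\sc L. Gauckler, Ch. Lubich}, Splitting integrators for nonlinear Schr\"odinger equations over long times, Found. Comput. Math. 10 (2010), pp. 275--302.

\bibitem{GT} {\sc F. Gesztesy, E. Tsekanovskii}, On matrix-valued Herglotz functions, Math. Nachr. 218 (2000), pp. 61--138.

\bibitem{GTV} {\sc J. Ginibre, Y. Tsutsumi, G. Velo}, On the Cauchy problem for the Zakharov system, J. Funct. Anal. 151 (1997), pp. 384--436.

\bibitem{GK} {\sc B. Gr\'ebert, T. Kappeler}, The Defocusing NLS Equation and Its Normal Form, European Mathematical Society, Z\"urich, 2014.

\bibitem{GO} {\sc Z. Guo, T. Oh}, Non-existence of solutions for the periodic cubic NLS below $L^2$, Int. Math. Res. Not. (2018), pp. 1656--1729.

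\bibitem{HLW} {\sc E. Hairer, Ch. Lubich, G. Wanner}, Geometric Numerical Integration, 2nd ed., Springer, Berlin, 2006.

\bibitem{HKV} {\sc B. Harrop-Griffiths, R. Killip, M. Vi\c{s}an}, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi 12 (2024), e6.

\bibitem{HS} {\sc B. Helffer, J. Sj\"ostrand}, \'Equation de Schr\"odinger avec champ magn\'etique et \'equation de Harper, Lecture Notes in Phys. 345, Springer, Berlin, 1989, pp. 118--197.

\bibitem{JLM} {\sc S. Jin, C. D. Levermore, D. W. McLaughlin}, The semiclassical limit of the defocusing NLS hierarchy, Comm. Pure Appl. Math. 52 (1999), pp. 613--654.

\bibitem{LW} {\sc B. Li, Y. Wu}, A fully discrete low-regularity integrator for the 1D periodic cubic nonlinear Schr\"odinger equation, Numer. Math. 149 (2021), pp. 151--183.

\bibitem{Lubich} {\sc Ch. Lubich}, On splitting methods for Schr\"odinger--Poisson and cubic nonlinear Schr\"odinger equations, Math. Comp. 77 (2008), pp. 2141--2153.

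\bibitem{LWW} {\sc S. Luo, B. Wang, Y. Wang}, An explicit third-order low-regularity integrator for the cubic nonlinear Schr\"odinger equation, arXiv:2610.34918.

\bibitem{ORS} {\sc A. Ostermann, F. Rousset, K. Schratz}, Fourier integrator for periodic NLS: low regularity estimates via discrete Bourgain spaces, J. Eur. Math. Soc. 25 (2023), pp. 3913--3952.

\bibitem{OS} {\sc A. Ostermann, K. Schratz}, Low regularity exponential-type integrators for semilinear Schr\"odinger equations, Found. Comput. Math. 18 (2018), pp. 731--755.

\bibitem{Tao} {\sc T. Tao}, Nonlinear Dispersive Equations: Local and Global Analysis, CBMS Reg. Conf. Ser. Math. 106, Amer. Math. Soc., Providence, 2006.

\bibitem{WY} {\sc Y. Wu, F. Yao}, A first-order Fourier integrator for the nonlinear Schr\"odinger equation on $\T$ without loss of regularity, Math. Comp. 91 (2022), pp. 1213--1235; arXiv:2010.02672.

\bibitem{ZS} {\sc V. E. Zakharov, A. B. Shabat}, Interaction between solitons in a stable medium, Soviet Phys. JETP 37 (1973), pp. 823--828.

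\end{thebibliography}

\end{document}
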